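\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\let\eps\varepsilon
\newcommand{\tpl}[1]{\mathbf{#1}}
\newcommand{\rev}[1]{\overleftarrow{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\lk}[2]{\langle\tpl a_{#1},\tpl a_{#2}\rangle}

\title{Decomposing Dirac hypergraphs into tight Hamilton cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Hamilton decomposition of a $k$-uniform hypergraph is a partition of its edges into spanning tight cycles. We prove that for $k\ge4$ every large regular $k$-uniform hypergraph on $n$ vertices with minimum codegree at least $(1/2+o(1))n$ has a Hamilton decomposition, provided that its degree is divisible by $k$. The constant $1/2$ is best possible. For $k=3$ the statement is false, and we show that a system of congruences modulo $3$ is the only further obstruction.

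This settles a conjecture of Cheng, Glock and Lane, and replaces the approximate Hamilton decompositions of Joos, K\"uhn and Sch\"ulke by exact ones when the host is regular. The proof develops the reservoir paths of Allen, Koch, Parczyk and Person so that they control the edges they use as well as the vertices.
\end{abstract}
\maketitle

\section{Introduction}

Walecki showed in the nineteenth century that every complete graph of odd order can be decomposed into Hamilton cycles. How far from complete can a graph be if we are still to guarantee this? It has to be regular of even degree. By the work of K\"uhn and Osthus~\cite{KO} and of Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT}, nothing more is needed in a large $n$-vertex graph of degree at least $n/2$. So Dirac's condition for one Hamilton cycle already gives a full decomposition.

Now let $G$ be a $k$-uniform hypergraph, or \emph{$k$-graph}, on $n$ vertices. It is \emph{$r$-regular} if each vertex lies in $r$ edges. A \emph{neighbour} of a $(k-1)$-set $S$ is a vertex $v$ such that $S\cup\{v\}$ is an edge, and the \emph{minimum codegree} $\delta(G)$ is the least number of neighbours of a $(k-1)$-set. A \emph{tight cycle} has cyclically ordered vertices, with the intervals of length $k$ as its edges. A \emph{Hamilton decomposition} of $G$ is a partition of $E(G)$ into tight cycles on $n$ vertices.

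R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS} proved that $\delta(G)\ge(1/2+o(1))n$ forces one tight Hamilton cycle. Bailey and Stevens~\cite{BS} conjectured that the complete $k$-graph has a Hamilton decomposition whenever $n$ divides $\binom nk$. Approximate decompositions of quasirandom hypergraphs were found by Frieze, Krivelevich and Loh~\cite{FKL}, Bal and Frieze~\cite{BF}, and Ehard and Joos~\cite{EJ}.

The closest earlier result is due to Joos, K\"uhn and Sch\"ulke~\cite{JKS}. They call $G$ \emph{$\eta$-intersecting} if any two $(k-1)$-sets, distinct or not, have at least $\eta n$ common neighbours. They show that in an almost regular $\eta$-intersecting $k$-graph one can cover all but $o(n^k)$ edges by edge-disjoint tight Hamilton cycles. Exact decompositions into tight cycles which need not be spanning were obtained for $\delta(G)\ge(2/3+o(1))n$ by Piga and Sanhueza-Matamala~\cite{PS} when $k=3$, and by Lo, Piga and Sanhueza-Matamala~\cite{LPS} in general.

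\subsection{Main result}
Cheng, Glock and Lane~\cite{CGL} recently decomposed regular $k$-graphs with $\delta(G)\ge(1/2+o(1))n$ and $k\mid n$ into perfect matchings. They conjectured~\cite[Conjecture~47]{CGL} that under the same codegree condition every $r$-regular $k$-graph with $k\mid r$ has a Hamilton decomposition. The case $k=2$ was discussed above. We settle all other cases.

\begin{theorem}\label{thm:dirac}\leavevmode
\begin{enumerate}
\item[(a)] For each $k\ge4$ and $\alpha>0$ there is $n_0$ such that every $r$-regular $k$-graph $G$ on $n\ge n_0$ vertices with $k\mid r$ and $\delta(G)\ge(1/2+\alpha)n$ has a Hamilton decomposition.
\item[(b)] For each $n$ divisible by $9$ there is an $r$-regular $3$-graph $G$ on $n$ vertices with $3\mid r$ and $\delta(G)\ge2n/3-3$ which has no Hamilton decomposition.
\end{enumerate}
\end{theorem}

The constant $1/2$ in (a) is optimal. Let $2k\mid n$, fix half of the vertices, and take all $k$-sets whose intersection with this half has size neither $1$ nor $k-1$. This $k$-graph is regular. After deleting fewer than $k$ perfect matchings its degree is divisible by $k$ and its minimum codegree is at least $n/2-2k$. But a tight cycle with an edge inside one half cannot leave that half.

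We deduce (a) from a necessary and sufficient condition which holds for all $k\ge3$ and all intersecting hosts, even those of small density. A \emph{cocycle} of $G$ is a map $\omega\colon V(G)^2\to\ZZ_k$ with $\omega(u,u)=0$ and $\omega(u,v)=-\omega(v,u)$ such that
\begin{equation}\label{eq:cocycle}
\omega(u,v)+\omega(v,w)=\omega(u,w)\qquad\text{whenever $u,v,w$ lie in a common edge.}
\end{equation}
For an edge $e$ and $u\in e$ put $\omega(e):=\sum_{v\in e}\omega(u,v)$. By~\eqref{eq:cocycle}, replacing $u$ by $u'\in e$ changes this by $k\,\omega(u',u)=0$.

\begin{theorem}\label{thm:main}
For each $k\ge3$ and $\eta>0$ there is $n_0$ such that a regular $\eta$-intersecting $k$-graph $G$ on $n\ge n_0$ vertices has a Hamilton decomposition if and only if
\begin{equation}\label{eq:criterion}
\sum_{e\in E(G)}\omega(e)=0\qquad\text{for every cocycle $\omega$ of $G$.}
\end{equation}
\end{theorem}

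If every triple of vertices lies in an edge, then~\eqref{eq:criterion} just says that $k$ divides the degree (Fact~\ref{fact}). This is automatic for $k\ge4$, and it also holds in the complete $3$-graph.

Our starting point is the reservoir method as used by Allen, Koch, Parczyk and Person~\cite{AKPP} to find a tight Hamilton cycle in a random hypergraph, following~\cite{ABKP,RRS}. Their reservoir structure contains two tight paths with the same ends, one of which omits a designated vertex. It consists of a cycle of `spikes' and of paths between spikes which can be traversed in either direction. Linking many such structures gives a path whose reservoir vertices may be borrowed freely. In a decomposition this is not enough, because rerouting a path releases some edges and consumes others. We therefore let the reservoir paths of different Hamilton cycles share structures, so that whatever one releases another takes.

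Some further ideas come from design theory. Absorbing every possible remainder of a random reserve by splitting it into bounded pieces is the refined absorption of Delcourt and Postle~\cite{DP}. Random greedy embeddings with bounded loads, and the passage from integral to actual decompositions, appear in Keevash's work~\cite{Kee}, and our trades play the role of the transformers in~\cite{BKLO}. The example for (b), and the bookkeeping by ordered pairs for $k=3$, are modelled on~\cite{PS}. The main new step is to build all the structures we need knowing only that \emph{two} $(k-1)$-sets have common neighbours (Lemmas~\ref{lem:lattice} and~\ref{lem:edges}).

\smallskip
\paragraph{\bf Organisation.}
Section~\ref{sec:overview} fixes notation and outlines the argument. Section~\ref{sec:main} states four key lemmas and derives both theorems from them. The lemmas are proved in Sections~\ref{sec:connect}--\ref{sec:cover}.

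\section{An informal proof overview}\label{sec:overview}

\subsection{Notation and tools}
We write $S+v$ for $S\cup\{v\}$. Bold letters denote tuples of distinct vertices, and an arrow, as in $\rev{\tpl u}$, reverses a tuple or path. A \emph{path} is a sequence of at least $k-1$ distinct vertices in which any $k$ consecutive ones form an edge. It is a \emph{$\tpl u$--$\tpl v$ path} if its first $k-1$ vertices are $\tpl u$ and its last $k-1$ are $\tpl v$. Its other vertices are \emph{interior}. If $\tpl u$ and $\tpl v$ are disjoint, then $u_j$ has degree $j$ in the path, $v_j$ has degree $k-j$, and interior vertices have degree $k$. A \emph{cycle} is a tight cycle on at least $2k$ vertices.

A \emph{chain} is a $\ZZ_k$-linear combination of symbols $[u,v]=-[v,u]$ with $u\neq v$. Cocycles act linearly on chains. An edge $e$ with a chosen \emph{centre} $u\in e$ has chain $\chi(e):=\sum_{v\in e\setminus\{u\}}[u,v]$, on which $\omega$ takes the value $\omega(e)$. When $k=3$, edges of paths and cycles are by default centred at their middle vertex. The edge $(x,y,z)$ then has chain $[y,z]-[x,y]$, so these chains telescope.

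A \emph{coboundary} is a cocycle of the form $\omega(u,v)=c(v)-c(u)$. It satisfies $\omega(e)=\sum_{v\in e}c(v)$.

\begin{fact}\label{fact}
Let $G$ be an $\eta$-intersecting $k$-graph. If every triple lies in an edge, in particular if $k\ge4$, then every cocycle is a coboundary. For all $k\ge3$, every cocycle sums to zero over the edges of any cycle of $G$.
\end{fact}
\begin{proof}
For the first statement fix a vertex $z$ and put $c(v):=\omega(z,v)$. The second follows for $k\ge4$ since cycles are $k$-regular, and for $k=3$ by telescoping.
\end{proof}

Besides the usual Chernoff bounds we use the following consequence of stochastic domination. Let $Z$ be a sum of indicators, the $i$th of which has probability at most $p_i$ given any history. If $\sum_ip_i\le\mu$, then
\begin{equation}\label{eq:chernoff}
\mathbb P[Z\ge2\mu]\le e^{-\mu/3}.
\end{equation}
There is a constant $d_0$ such that on every finite set there is a graph of maximum degree at most $d_0$ in which each cut has at least as many edges as its smaller side has vertices. We call it an \emph{expander}. One can take random regular graphs on large sets~\cite{Bol} and complete graphs on small ones. Finally we need a matching theorem.

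\begin{theorem}[Ehard, Glock and Joos~{\cite[Theorem~1.2]{EGJ}}]\label{thm:EGJ}
Let $\delta\in(0,1)$, $q\ge2$ and $\xi:=\delta/(50q^2)$, and let $\Delta$ be sufficiently large. Let $\cH$ be a $q$-graph with at most $\exp(\Delta^{\xi^2})$ edges, in which each vertex lies in at most $\Delta$ edges and each pair in at most $\Delta^{1-\delta}$. Given at most $\exp(\Delta^{\xi^2})$ non-negative weight functions $g$ on $E(\cH)$, each with $g(E(\cH))\ge\Delta^{1+\delta}\max g$, there is a matching $\mathcal M$ with $g(\mathcal M)=(1\pm\Delta^{-\xi})g(E(\cH))/\Delta$ for all of them.
\end{theorem}

\subsection{Overview of the proof}
From now on, unless stated otherwise, $G$ is an $\eta$-intersecting $km$-regular $k$-graph on a set $V$ of $n$ vertices, and $n$ is large compared with all constants. Implicit constants depend only on $k$ and $\eta$. Note that $m=\Theta(n^{k-1})$.

We index the required Hamilton cycles by \emph{colours} $a\in[m]$. Vertices and colours are \emph{points}. A \emph{token} is a pair $(a,v)$ of a colour and a vertex. Edges and tokens are \emph{items}. We regard items as sets of points, and write $\Omega$ for the set of all items. A path or cycle of colour $a$ \emph{covers} its edges and the tokens $(a,v)$ at its vertices. Our task is to partition $\Omega$ into $m$ cycles, one of each colour.

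Define vectors in $\ZZ^V$ by
\[
\partial e:=\sum_{v\in e}v\qquad\text{and}\qquad\partial(a,v):=-kv,
\]
and extend $\partial$ additively. A set $L$ of items is \emph{balanced} if $\partial L=0$. A balanced set $L\subseteq\Omega$ is \emph{admissible} if every cocycle of $G$ sums to zero over its edges. Coloured cycles are admissible by Fact~\ref{fact}, and~\eqref{eq:criterion} says that $\Omega$ is admissible.

We first choose a sparse random \emph{reservoir} $X\subseteq\Omega$. We then build one \emph{reservoir path} in each colour. Together these paths can be rerouted, without changing their ends, to cover any admissible subset of $X$ in addition to the items they already cover. Next we cover almost all other items by paths of bounded length. Borrowing items from $X$, we cover the rest and join the paths of each colour into a cycle. The unused part of $X$ is then admissible, so the reservoir paths take it in.

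\section{Four key lemmas and the proofs of the theorems}\label{sec:main}

\subsection{Four key lemmas}
A family of sets of points, with repetitions allowed, is \emph{$\beta$-bounded} if each $j$-set of vertices with $0\le j\le k-1$ lies in at most $\beta n^{k-j}$ members, and each colour lies in at most $\beta n$ members. The \emph{ends} of a $\tpl u$--$\tpl v$ path of colour $a$ are the sets $\tpl u+a$ and $\tpl v+a$.

A \emph{rooted} $k$-graph has a specified set of vertices, its roots, which contains no edge.

\begin{definition}
A finite rooted $k$-graph with $s$ non-roots is \emph{abundant} if for every $\theta>0$ there is $c>0$ such that the following holds for large $n$. Let $H$ be an $n$-vertex $k$-graph, and let $U\subseteq V(H)$ contain at least $\theta n$ common neighbours of any two $(k-1)$-sets. Then every injection of the roots into $V(H)$ extends to at least $cn^s$ embeddings which send the non-roots into $U$.
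\end{definition}

\begin{lemma}[Connecting Lemma]\label{lem:connect}
For disjoint $(k-1)$-tuples $\tpl u$ and $\tpl v$ there is an abstract $\tpl u$--$\tpl v$ path with at least $2k$ interior vertices which is abundant when rooted at $\tpl u\cup\tpl v$.
\end{lemma}

We fix such a path and call its copies \emph{connectors}. Each edge of a connector contains an interior vertex and meets at most one of $\tpl u$ and $\tpl v$.

A \emph{pattern} consists of finitely many abstract vertices and colours, some of them designated as roots, and a set of items on these points. We require that each item contains a non-root point, and that the vertices and edges form an abundant rooted $k$-graph. Non-root points are called \emph{new}.

A \emph{request} is a pattern whose roots have been placed injectively in $V\cup[m]$, together with two sets of points called \emph{anchors}. For each item of the pattern, one anchor must contain all roots of that item. By default both anchors equal the set of roots. To \emph{embed} the request is to extend the placement injectively to all its points. This \emph{enlarges} both anchors by the images of the new points.

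All patterns we use come from a finite list depending only on $k$. We fix $M=M(k)$ which bounds the number of points in these patterns and in all anchors we use. A set $\Omega'\subseteq\Omega$ is \emph{$\theta$-rich} if
\begin{enumerate}
\item[(R1)] for any two $(k-1)$-sets $S,S'$ and any at most $M$ colours, there are at least $\theta n$ vertices $v$ such that $\Omega'$ contains $S+v$, $S'+v$ and the tokens of these colours at $v$, and
\item[(R2)] for any at most $M$ vertices, there are at least $\theta n^{k-1}$ colours whose tokens at these vertices all lie in $\Omega'$.
\end{enumerate}
The set $\Omega$ is $\theta$-rich for some $\theta=\theta(k,\eta)>0$. Deleting a $\beta$-bounded set of items lowers $\theta$ by at most $(M+2)\beta$.

\begin{lemma}[Embedding Lemma]\label{lem:embed}
For each $\theta>0$ there are $C,\beta_0>0$ such that the following holds for $0<\beta\le\beta_0$. Let $\Omega'$ be $\theta$-rich, and suppose that the anchors of some requests form a $\beta$-bounded family. Then the requests can be embedded using pairwise disjoint sets of items of $\Omega'$, in such a way that the family of enlarged anchors and the set of used items are $C\beta$-bounded.
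\end{lemma}

To \emph{join} two disjoint paths of colour $a$ we request a connector from the last $k-1$ vertices of one to the first $k-1$ of the other, with tokens of colour $a$ at its interior vertices. The anchors are the two ends in question.

\begin{lemma}[Reservoir Lemma]\label{lem:res}
There is $\rho_0=\rho_0(k,\eta)>0$ such that the following holds for $0<\eps\le\rho\le\rho_0$. Let $G_0$ be a spanning subgraph of $G$ with the same cocycles as $G$, and let $X\subseteq\Omega\setminus E(G_0)$. Suppose that $X$ and $E(G_0)$ are $\rho$-bounded. Then there are an $O(\rho)$-bounded set $A\subseteq\Omega\setminus X$ and, for each colour $a$, disjoint $(k-1)$-tuples $\tpl u_a,\tpl v_a$ such that
\begin{enumerate}
\item[(i)] the sets $\tpl u_a+a$ and $\tpl v_a+a$ form an $O(\eps)$-bounded family, and
\item[(ii)] for every admissible $L\subseteq X$, the set $A\cup L$ can be partitioned into paths $P_1(L),\dots,P_m(L)$, where $P_a(L)$ is a $\tpl u_a$--$\tpl v_a$ path of colour $a$.
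\end{enumerate}
\end{lemma}

In the last lemma it matters that the remainder can be far sparser than $\Omega\setminus W$.

\begin{lemma}[Covering Lemma]\label{lem:cover}
There is $\gamma=\gamma(k,\eta)>0$ such that the following holds for $0<\eps\le\gamma$. Suppose that $W\subseteq\Omega$, that $\Omega\setminus W$ is $\gamma$-bounded, and that $\|\partial W\|_\infty\le\eps n^{k-1}$. Then there are coloured paths covering disjoint subsets of $W$ such that their ends and the uncovered items of $W$ form an $O(\eps)$-bounded family.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}
Necessity follows from Fact~\ref{fact}. So assume~\eqref{eq:criterion}. Applying it to the coboundary of the indicator of a vertex shows that the degree is $km$ for an integer $m$. Choose $\rho$ small in terms of $k$ and $\eta$, and then $\eps$ small in terms of $\rho$.

\subsubsection*{Choosing the reservoir}
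Independently give each item label $1$ with probability $\rho$, label $2$ with probability $\rho$, and otherwise no label. Let $X$ be the set of items with label $1$, and let $G_0$ consist of the edges with label $2$. Recall that $\partial\Omega=0$. By Chernoff's inequality there is $\theta=\theta(k,\eta,\rho)>0$ such that with high probability $X$ and $E(G_0)$ are $2\rho$-bounded, $X$ is $2\theta$-rich, $G_0$ is $\theta$-intersecting, and $\|\partial X\|_\infty=o(n^{k-1})$. Fix such an outcome.

For $k\ge4$, Fact~\ref{fact} shows that $G_0$ and $G$ have the same cocycles. For $k=3$, a random choice gives a set $U$ of at most $\log^2n$ vertices which contains a common $G_0$-neighbour of any two pairs. Let $\omega$ be a cocycle of $G_0$ vanishing on $U^2$. For $u\notin U$ and $w,w'\in U$, a common neighbour $z\in U$ of $uw$ and $uw'$ gives $\omega(w,u)=\omega(z,u)=\omega(w',u)$. So for every vertex $u$ the value $c(u):=\omega(w,u)$ is independent of $w\in U$. A neighbour of $uv$ in $U$ now gives $\omega(u,v)=c(v)-c(u)$.

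Hence the coboundaries have codimension at most $|U|^2$ among the cocycles of $G_0$. While some cocycle of $G_0$ violates~\eqref{eq:cocycle} on an edge of $G$, add that edge to $G_0$, removing it from $X$ if necessary. Each step lowers the dimension, so at most $\log^4n$ edges are moved.

In all cases $G_0$ now has the same cocycles as $G$, the sets $X$ and $E(G_0)$ are disjoint and $3\rho$-bounded, $X$ is $\theta$-rich, and $\|\partial X\|_\infty=o(n^{k-1})$.

\subsubsection*{Covering almost all items}
Apply Lemma~\ref{lem:res}, with $3\rho$ in place of $\rho$. The paths $P_a(\emptyset)$ partition $A$. Interior vertices of a coloured path contribute nothing to $\partial$, so (i) gives $\|\partial A\|_\infty=O(\eps n^{k-1})$. Thus $W:=\Omega\setminus(A\cup X)$ satisfies $\|\partial W\|_\infty=O(\eps n^{k-1})$, and its complement is $O(\rho)$-bounded. Lemma~\ref{lem:cover} gives disjoint coloured paths in $W$ such that their ends and the uncovered items of $W$ are $O(\eps)$-bounded.

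\subsubsection*{Covering the rest and closing the cycles}
We extend each uncovered item of $W$ to a coloured path with one edge. For an edge we request a new colour and its $k$ tokens on that edge. For a token $(a,v)$ we request an edge consisting of $v$ and $k-1$ new vertices, with tokens of colour $a$ at the new vertices. Lemma~\ref{lem:embed} embeds these requests in $X$. As $\eps$ is small in terms of $\theta$, the unused part of $X$ remains $\theta/2$-rich.

Order the paths of each colour $a$, including $P_a(\emptyset)$, cyclically. All their ends together are $C'\eps$-bounded, where $C'$ does not depend on $\eps$. So a second application of Lemma~\ref{lem:embed} joins all consecutive paths using unused items of $X$. We obtain one cycle in each colour. These cycles are disjoint as sets of items, and they cover $\Omega\setminus L$ for some $L\subseteq X$.

\subsubsection*{Using the reservoir property}
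Since $\Omega$ and the cycles are admissible, so is $L$. Replace each $P_a(\emptyset)$ by $P_a(L)$. Every item is now covered exactly once. The tokens show that each cycle visits every vertex once, and the edges show that the cycles decompose $G$. \qed

\subsection{Proof of Theorem~\ref{thm:dirac}}
In (a), $G$ is $2\alpha$-intersecting. By Fact~\ref{fact} each cocycle is the coboundary of some $c$, so $\sum_e\omega(e)=r\sum_vc(v)=0$. Theorem~\ref{thm:main} applies.

For (b), split the vertices into equal classes $V_0,V_1,V_2$, and take all triples which do not meet all three classes. Obtain $G$ by deleting a perfect matching which consists of one triple of each of the types $001$, $112$ and $220$, and otherwise of triples inside classes. Then $\delta(G)\ge2n/3-3$, and $G$ is regular of degree $\binom{n-1}2-(n/3)^2-1\equiv0\pmod3$.

Let $\omega$ be $1$ on $V_0\times V_1$, $-1$ on $V_1\times V_0$, and $0$ elsewhere. This is a cocycle of $G$. Its value is $1$ on edges of type $001$, $-1$ on edges of type $011$, and $0$ on all others. Before the deletion the first two types were equally numerous, so $\sum_{e\in E(G)}\omega(e)=-1$. By telescoping, the sum over any cycle is $0$. \qed

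\section{Proofs of the Connecting Lemma and the Embedding Lemma}\label{sec:connect}

\subsection{Preliminaries}
A set of roots with no edges is abundant, and the following operations preserve abundance.
\begin{enumerate}
\item[(A1)] Add a new vertex and at most two edges containing it.
\item[(A2)] Attach a new copy of an abundant rooted $k$-graph, identifying its roots with distinct existing vertices.
\item[(A3)] Duplicate a non-root $w$, that is, add a vertex $w'$ and an edge $S+w'$ for each edge $S+w$.
\item[(A4)] Delete edges or non-roots.
\end{enumerate}
Only (A3) is not immediate. Group the at least $cn^s$ embeddings by their restriction to the vertices other than $w$. By the Cauchy--Schwarz inequality there are at least $c^2n^{s+1}-n^s$ ordered pairs of distinct embeddings in a common group, as required.

Let $\tpl x$ and $\tpl y$ be ordered edges which agree in a set $I$ of positions. Go through the other positions one by one. At position $j$, replace the $j$th entry of both current tuples by one unused vertex which is a common neighbour of the two sets of remaining entries. At the end the tuples coincide. We get a sequence of ordered edges from $\tpl x$ to $\tpl y$ in which consecutive terms differ in exactly one position, and this position is outside $I$. We call this a \emph{zipper}; it is akin to the tight links of~\cite{APP}. A zipper can be created by (A1).

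\subsection{Proof of Lemma~\ref{lem:connect}}
Use (A1) to create paths $(\tpl u,\tpl x)$ and $(\tpl y,\tpl v)$, where $\tpl x$ and $\tpl y$ are $k$-tuples of new vertices, and then a zipper from $\tpl x$ to $\tpl y$. Write down $\tpl u$, then all terms of the zipper in order, and then $\tpl v$. Any $k$ consecutive entries form an edge, because a window lying across two consecutive terms has the same vertex set as one of them. Only non-roots are repeated. Replacing repetitions by duplicates, using (A3) and (A4), gives the path. \qed

\subsection{Proof of Lemma~\ref{lem:embed}}
Let $c\le1$ be an abundance constant for $\theta/2$ which works for all patterns in our list, and put $C_1:=(2M)^k/c+1+3M/\theta$. We embed the requests one at a time, and stop if the anchors enlarged so far cease to be $4C_1\beta$-bounded.

Each used item lies in an enlarged anchor, and a request uses at most $2^M$ items. So until we stop, the used items are $C\beta$-bounded with $C:=2^{M+2}C_1$. If $\beta_0$ is small, the unused items of $\Omega'$ are then $\theta/2$-rich. Call these items \emph{free}.

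For the next request, let $U$ be the set of vertices whose tokens in all its root colours are free. By (R1) and abundance, its $s$ new vertices can be placed in $U$ in at least $cn^s$ ways which use only free edges. Choose one uniformly. Then choose its new colours in turn, each uniformly among the colours not yet in this request whose tokens at all its vertices are free. By (R2) there are at least $\theta n^{k-1}/3$ choices each time.

Fix a $j$-set $S$ of vertices, where $j\le k-1$. Given any history, the enlargement of an anchor $K$ contains $S$ with probability at most $c^{-1}(M/n)^{|S\setminus K|}$. The sum of these bounds over all anchors is at most
\[
\sum_{S'\subseteq S}\beta n^{k-|S'|}c^{-1}(M/n)^{j-|S'|}\le C_1\beta n^{k-j}.
\]
For a fixed colour the corresponding sum is at most $\beta n+\beta n^k\cdot3M/(\theta n^{k-1})\le C_1\beta n$. Apply~\eqref{eq:chernoff} separately to the first and the second anchors, and take a union bound over all sets $S$ and all colours. With high probability we never stop. \qed

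\section{Proof of the Reservoir Lemma}

\subsection{Idea}
We first build a reservoir structure for a single bounded set of items. A cycle of four spikes lets us take in the edges of one cycle. An algebraic argument writes a general edge set as a signed sum of cycles, and duplicating vertices makes these cycles edge-disjoint. Tokens are dealt with afterwards.

We can afford only boundedly many structures for each item of $X$. We therefore also build a network of bounded degree which passes degree imbalances between items. It splits any admissible $L$, together with the items of the network itself, into bounded pieces from a list fixed in advance.

\subsection{Reservoir structures}
All $k$-graphs in this subsection are abstract, and we identify them with their edge sets and indicator vectors. A finite $k$-graph is \emph{neutral} if
\begin{itemize}
\item $k\ge4$ and all its degrees are divisible by $k$, or
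\item $k=3$ and its edges can be given centres such that their chains sum to zero.
\end{itemize}

A \emph{trade} is a finite list of pairs of paths $(P_i,P_i')$, where both members of a pair are $\tpl u_i$--$\tpl v_i$ paths for the same disjoint tuples $\tpl u_i,\tpl v_i$. The lists $(P_i)$ and $(P_i')$ are its two \emph{states}. We write $F\leftrightarrow F'$ if there are an abundant $k$-graph $D$ rooted at $V(F)\cup V(F')$ and a trade whose states decompose the edge sets $D\cup F$ and $D\cup F'$ respectively.

\begin{claim}\label{cl:spike}
For every cycle $C$ we have $\emptyset\leftrightarrow C$.
\end{claim}
\begin{proof}
For disjoint $(k-1)$-tuples write $\lk ij$ for the path $(\rev{\tpl a_i},\tpl a_j)$, which has the same edges as $\lk ji$. Choose a segment $\lk12$ of $C$. The other edges of $C$ form an $\tpl a_2$--$\rev{\tpl a_1}$ path $Q$.

By (A1), add a tuple $\tpl a_3$ and the path $\lk23$. Then add a tuple $\tpl a_4$ and both paths $\lk14$ and $\lk34$; each vertex of $\tpl a_4$ completes two edges. The four tuples form a cycle of spikes in the sense of~\cite{AKPP}. Attach a connector $R$ from $\tpl a_2$ to $\rev{\tpl a_4}$. Concatenating paths along their common tuples, put
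\begin{align*}
P_1&:=\lk34, & P_1'&:=\lk32\,Q\,\lk14,\\
P_2&:=\lk14\,\rev R\,\lk23, & P_2'&:=\lk12\,R\,\lk43.
\end{align*}
Each state uses every added edge once. The second also uses $Q$ and $\lk12$, which together form $C$.
\end{proof}

A \emph{switch} $\sigma$ is given by $(k-1)$-sets $T,T'$ sharing exactly $k-2$ vertices, and two further vertices $x,y$. Its sides are
\[
\sigma^+:=\{T+x,\;T'+y\}\qquad\text{and}\qquad\sigma^-:=\{T+y,\;T'+x\}.
\]

\begin{claim}\label{cl:switch}
For every switch we have $\sigma^+\leftrightarrow\sigma^-$.
\end{claim}
\begin{proof}
Order $T\cap T'$ as $\tpl s$, and write $T=\tpl s+p$ and $T'=\tpl s+q$. By (A1), add vertices $w_{k-1},\dots,w_1$ in this order so that $(\tpl w,x,\tpl s)$ and $(\tpl w,y,\tpl s)$ are paths, where $\tpl w=(w_1,\dots,w_{k-1})$. The first state consists of $(\tpl w,x,\tpl s,p)$ and $(\tpl w,y,\tpl s,q)$. The second is obtained by exchanging $x$ and $y$.
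\end{proof}

Call an infinite $k$-graph \emph{generic} if any two $(k-1)$-sets have infinitely many common neighbours, and any two disjoint $(k-1)$-tuples are joined by infinitely many connectors with disjoint interiors.

\begin{lemma}\label{lem:lattice}
In a generic $k$-graph $H$, every neutral finite subgraph $F$ is an integer combination of cycles of $H$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the free abelian group on $E(H)$ modulo the subgroup generated by the cycles, and let $f$ be the quotient map. We must show that $f(F)=0$.

Fix a $(k-1)$-tuple $\tpl o$ disjoint from $V(F)$. For a $(k-1)$-tuple $\tpl t$ disjoint from $\tpl o$, let $\varphi(\tpl t):=f(P)$, where $P$ is any $\tpl o$--$\tpl t$ path. This is well defined, because any two such paths can be closed into cycles by the same connector. From now on all vertices are taken outside $\tpl o$.

For an ordered edge $\tpl x$ put $\Phi(\tpl x):=\varphi(x_1,\dots,x_{k-1})$. Some path from $\tpl o$ to $(x_1,\dots,x_{k-1})$ avoids $x_k$, and appending $x_k$ to it gives
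\begin{equation}\label{eq:rot}
\Phi(x_2,\dots,x_k,x_1)=\Phi(\tpl x)+f(\tpl x).
\end{equation}
Rotating $k$ times shows that $kf(\tpl x)=0$. Rotating $i$ times moves $x_i$ to the last position, which $\Phi$ ignores. Hence for ordered edges $\tpl x,\tpl x'$ which differ only in position $i$,
\begin{equation}\label{eq:step}
\Phi(\tpl x')-\Phi(\tpl x)=i\bigl(f(\tpl x)-f(\tpl x')\bigr).
\end{equation}

Let $e=S+u+v$ be an edge, let $w$ be a common neighbour of $S+u$ and $S+v$, and put
\[
\psi_e(u,v):=f(S+v+w)-f(S+u+w).
\]
Take an ordering of $e$ with $u$ in position $i$ and $v$ in position $j$. We can exchange these two entries by the steps $(u,v)\to(u,w)\to(v,w)\to(v,u)$. Adding the three instances of~\eqref{eq:step}, we find that
\begin{equation}\label{eq:swap}
\text{exchanging $u$ and $v$ increases $\Phi$ by }(j-i)\,\psi_e(u,v).
\end{equation}
The case $(i,j)=(1,2)$ shows that $\psi_e(u,v)$ is independent of $w$.

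It is also independent of $e$. Indeed, suppose that two ordered edges begin with $(u,v)$ and differ in one later position. Subtract~\eqref{eq:step} for this pair from~\eqref{eq:step} for the pair with $u$ and $v$ exchanged. This shows that both edges give the same value. Any two ordered edges beginning with $(u,v)$ are linked by a zipper with $I=\{1,2\}$. So we may write $\psi(u,v)$, and we have $\psi(v,u)=-\psi(u,v)$ and $k\psi(u,v)=0$. Put $\psi(u,u):=0$.

The rotation in~\eqref{eq:rot} moves the first entry past each of the others in turn. By~\eqref{eq:swap},
\begin{equation}\label{eq:f}
f(e)=\sum_{v\in e}\psi(u,v)\qquad\text{for every }u\in e.
\end{equation}
Thus $f(e)$ is the value of $\psi$ on $\chi(e)$, whichever centre is used. For $k=3$, neutrality gives $f(F)=0$.

For $k\ge4$, any three vertices $u,v,w$ begin some ordered edge. Reverse them either by one exchange or by three exchanges of adjacent entries. By~\eqref{eq:swap},
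\[
2\psi(u,w)=\psi(u,v)+\psi(u,w)+\psi(v,w).
\]
So $\psi(u,v)=c(v)-c(u)$, where $c(v):=\psi(z,v)$ for a fixed vertex $z$. Since $kc=0$, equation~\eqref{eq:f} gives $f(F)=\sum_v\deg_F(v)c(v)=0$.
\end{proof}

\begin{lemma}\label{lem:edges}
For every neutral $k$-graph $E$ we have $\emptyset\leftrightarrow E$.
\end{lemma}
\begin{proof}
The roots are the vertices of $E$.

\emph{An identity between cycles.}
Order each $e\in E$ as $(x_1,\dots,x_k)$; if $k=3$, put the centre given by neutrality in the middle. Attach connectors from $(x_2,\dots,x_k)$ to a new tuple, and from that tuple to $(x_1,\dots,x_{k-1})$. With $e$ they form a cycle $C_e$. The rooted $k$-graph $F:=\bigcup_e(C_e\setminus\{e\})$ is abundant and neutral.

Applying (A1) and (A2) countably often, extend $F$ to a generic $k$-graph $H$. Every edge of $H$ contains a non-root. By Lemma~\ref{lem:lattice}, applied to $F$, there are finite multisets $\cC^+,\cC^-$ of cycles with
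\begin{equation}\label{eq:identity}
\sum_{C\in\cC^+}C=E+\sum_{C\in\cC^-}C,
\end{equation}
where $\cC^+$ contains each $C_e$ once and all the other cycles lie in $H$.

\emph{Making the cycles disjoint.}
Form $H^*$ by replacing each non-root $w$ of $H$ by infinitely many duplicates, its \emph{clones}, one of which is $w$. Every finite subgraph of $H^*$ containing the roots is abundant. By~\eqref{eq:identity}, each non-root $w$ lies in equally many cycles of $\cC^+$ and $\cC^-$. In each of the two multisets, replace $w$ in the $j$th cycle containing it by its $j$th clone.

We keep the names $\cC^\pm$ for the resulting cycles. The cycles of $\cC^+$ are now edge-disjoint, with union $E\cup F^+$ for some $F^+\subseteq H^*$. Those of $\cC^-$ are edge-disjoint with union $F^-\subseteq H^*$. Every clone has the same degree in $F^+$ and $F^-$, and these two $k$-graphs project to the same multiset of edges of $H$.

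\emph{Comparing $F^+$ and $F^-$.}
Pair each $e\in F^+\setminus F^-$ with an edge $e'\in F^-\setminus F^+$ having the same projection, using every such $e'$ once. Replace the non-roots of $e$ one at a time by unused clones. Then, in the same order, replace these by the corresponding vertices of $e'$. The intermediate edges contain distinct non-empty sets of the unused clones. So they differ from each other, from those of other pairs, and from all edges of $F^\pm$.

Each step has the form $T+x\to T+y$, where $x,y$ are clones of one vertex. Represent it by an arc from $x$ to $y$. As the degrees in $F^+$ and $F^-$ agree, every clone has equal in- and out-degree. So the arcs split into directed cycles.

Consider one directed cycle, on clones of $w$, say. Choose a $(k-1)$-set $Z$ of unused vertices of $H$ with $Z+w\in H$. For each of its steps $T+x\to T+y$, take a zipper in $H$ from the projection of $T+x$ to $Z+w$, keeping $w$ fixed and using unused vertices. It lifts to distinct $(k-1)$-sets $T=T_0,T_1,\dots,T_{2k-2}=Z$ such that all $T_i+x$ and $T_i+y$ are edges of $H^*$. Take the switches given by $T_{i-1},T_i,x,y$ for $1\le i\le2k-2$.

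Their plus sides contain $T+x$ and $Z+y$, and their minus sides contain $T+y$ and $Z+x$. Every other edge involved belongs to this zipper alone and occurs once with each sign. Now sum over all steps. Each edge $Z+x$ occurs once with each sign, and so does each intermediate edge between $e$ and $e'$. We have therefore found switches $\sigma$ and a set $J$ of edges, disjoint from $F^+\cup F^-$, with
\begin{equation}\label{eq:switches}
\bigsqcup_\sigma\sigma^+=(F^+\setminus F^-)\sqcup J\qquad\text{and}\qquad\bigsqcup_\sigma\sigma^-=(F^-\setminus F^+)\sqcup J.
\end{equation}

\emph{The trade.}
To the abundant $k$-graph $F^+\cup F^-\cup J$ attach the structure of Claim~\ref{cl:switch} for each switch, and that of Claim~\ref{cl:spike} for each cycle of $\cC^+$ and of $\cC^-$. The result $D$ is abundant by (A2). In the first state, the switch structures cover their plus sides, and exactly the structures for $\cC^-$ take in their cycles. In the second, the switch structures cover their minus sides, and exactly the structures for $\cC^+$ take in their cycles. By~\eqref{eq:switches} the states decompose $D$ and $D\cup E$.
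\end{proof}

\begin{lemma}\label{lem:structure}
Let $B$ be a finite balanced set of items whose edges form a neutral $k$-graph. Then there are a pattern rooted at the points of $B$, with item set $D$, and a trade with a colour assigned to each pair, whose states partition $D$ and $D\cup B$ respectively.
\end{lemma}
We call this a \emph{reservoir structure} for $B$, and its states \emph{off} and \emph{on}.
\begin{proof}
Take the trade of Lemma~\ref{lem:edges} for the edges of $B$, and give each pair its own new colour. For a vertex $v$, let $I_v$ be the set of tokens at $v$ covered only in the second state. Let $I_v'$ be the set of those covered only in the first, and $B_v$ the set of tokens of $B$ at $v$. Comparing the degrees of $v$ in the two states gives $k|I_v|-k|I_v'|=k|B_v|$, since $B$ is balanced. Fix a bijection from $I_v$ to $I_v'\cup B_v$.

For each matched pair $(a,v)\mapsto(b,v)$, add new vertices and the two paths
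\[
Q=(q_1,\dots,q_{2k-2})\qquad\text{and}\qquad Q^+=(q_1,\dots,q_{k-1},v,q_k,\dots,q_{2k-2}).
\]
This is the absorber of~\cite{RRS}. Adding the $q_i$ in order is an instance of (A1). The paths are edge-disjoint, as all edges of $Q^+$ contain $v$. In the first state colour $a$ takes $Q^+$ and colour $b$ takes $Q$. In the second state they exchange paths. The only change in the items these two paths cover is that $(a,v)$ is replaced by $(b,v)$.

Now the tokens of $I_v\cup I_v'$ are covered once in each state, and those of $B_v$ are covered in the second state only. Every item covered in the first state contains a new point.
\end{proof}

\subsection{Proof}
We apply Lemma~\ref{lem:embed} a number of times bounded in terms of $k$. Each time, $\Omega'$ consists of the items outside $X\cup E(G_0)$ which have not been used. The excluded items always form an $O(\rho)$-bounded set. So for small $\rho_0$, the set $\Omega'$ is always $\theta$-rich for one fixed $\theta=\theta(k,\eta)$.

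\subsubsection*{Wires}
We use two kinds of pattern. For roots $u,v$, the \emph{pair wire} $Y_{uv}$ consists of connectors from $(u,v,w_3,\dots,w_{k-1})$ to a new tuple, and from that tuple to $(v,u,w_3,\dots,w_{k-1})$. The $w_i$ are new, and each vertex of the wire gets a token of one new colour. The degrees are $k-1$ at $u$, $k+1$ at $v$, and $k$ elsewhere. Hence
\[
\partial Y_{uv}=v-u.
\]
For $k=3$, the chains of its edges sum to $[v,u]-[u,v]=[u,v]$.

For a root $v$, take a cycle of a new colour through $v$, formed by a new edge and two connectors. Split its items into the token at $v$ and all the rest. These two parts are \emph{vertex wires}, with $\partial$ equal to $-kv$ and $kv$ respectively. For $k=3$ both have total chain zero.

\subsubsection*{Building the network}
Create a \emph{node} for each item of $X\cup E(G_0)$, and call that item its \emph{core}. For each pair of vertices $u,v$, link the nodes whose cores contain both by a graph path, in any order. For each vertex $v$, link the nodes whose cores contain $v$ by an expander. All these \emph{links} form a multigraph of maximum degree at most $k^2+kd_0$.

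Using Lemma~\ref{lem:embed}, complete each $e\in E(G_0)$ to a cycle of a new colour by two connectors. The node of $e$ \emph{owns} this coloured cycle. Next equip each link for $u,v$ with $k$ copies of $Y_{uv}$ and $k$ copies of $Y_{vu}$. Equip each link for $v$ with $k$ vertex wires of each sign.

The \emph{support} of a node consists of its core and the points of its cycle, if any, and of the wires on its links. To keep the supports bounded, split the links into $O(1)$ matchings and embed the wires one matching at a time. The wires on a link form one request, whose anchors are the current supports of its two nodes. By Lemma~\ref{lem:embed} and induction, the final supports form an $O(\rho)$-bounded family. Their sizes are bounded in terms of $k$.

Let $Y$ be the set of items in all owned cycles and all wires. For a node $N$, let $\Omega_N$ consist of its core, its cycle and the wires on its links.

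\begin{claim}\label{cl:route}
For every admissible $L\subseteq X$ there is a partition of $L\cup Y$ into sets $B_N\subseteq\Omega_N$, each of which is balanced and has a neutral set of edges.
\end{claim}
\begin{proof}
Give each item of $L$ to its node and each owned cycle to its owner. It remains to distribute the wires.

Choose arbitrary centres for the edges of $L$. The sum of their chains is annihilated by all cocycles of $G$, and so by all cocycles of $G_0$. Every submodule of a finite free $\ZZ_k$-module equals its double annihilator. Hence this sum is a combination of \emph{triangles} $[u,v]+[v,w]+[w,u]$, each inside an edge of $G_0$. We can therefore assign chains $z_N$ to the nodes, with $\sum_Nz_N=0$, as follows. If the core of $N$ is an edge $e\in L$, then $z_N=\chi(e)$. If it is an edge of $G_0$, then $z_N$ is a combination of triangles in that edge. Otherwise $z_N=0$.

Fix a pair $u,v$. Let $N_1,\dots,N_s$ be the nodes along its path, and let $\alpha_i$ be the coefficient of $[u,v]$ in $z_{N_i}$. Choose $j_i\in\{0,\dots,k-1\}$ congruent to $-(\alpha_1+\dots+\alpha_i)$, so that $j_0=j_s=0$. Give $j_i$ copies of $Y_{uv}$ on the link $N_iN_{i+1}$ to $N_i$, and all other wires on this link to $N_{i+1}$. Counting $Y_{vu}$ negatively, $N_i$ receives $j_i-j_{i-1}\equiv-\alpha_i$ copies of $Y_{uv}$.

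Do this for all pairs, and let $B_N'$ be the set of items which $N$ now holds. The map $[u,v]\mapsto v-u$ sends $\chi(e)$ to $\partial e$ modulo $k$, and sends triangles to zero. So $\partial B_N'=kb_N$ for an integer vector $b_N$ supported on the core. The entries of $\partial B'_N$ have absolute value at most $k+(k-1)^2$, so $\|b_N\|_\infty\le k$. As $L$ is balanced, $\sum_Nb_N=0$.

Now fix $v$. The sum of $b_N(v)$ over one side of a cut in the expander for $v$ has absolute value at most $k$ times the size of the smaller side. It is thus at most $k$ times the number of links in the cut. By the max-flow min-cut theorem there is an integer flow, of at most $k$ on each link, with net outflow $b_N(v)$ at each node $N$. If $j\ge0$ units flow along a link from $N$ to $N'$, give $j$ of its wires with $\partial=-kv$ to $N$ and all its other wires to $N'$. After doing this for all $v$, each node holds a balanced set $B_N$.

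For $k\ge4$, the edges of a balanced set are neutral. Let $k=3$. The wires held by $N$ have total chain $-z_N$, so we need centres for its other edges with total chain $z_N$. This is clear unless $N$ owns a cycle through an edge $uvw$ of $G_0$. In that case the cycle has total chain zero with its default centres. Say the default centre of $uvw$ is $u$. Moving it to $v$ adds $[u,v]+[v,w]+[w,u]$, and moving it to $w$ subtracts this triangle. One of the three choices gives $z_N$.
\end{proof}

\subsubsection*{Forming the reservoir paths}
For every node $N$ and every non-empty balanced $B\subseteq\Omega_N$ with neutral edge set, request a reservoir structure for $B$ from Lemma~\ref{lem:structure}. Both anchors are the support of $N$. There are $O(1)$ requests for each node, and the sets $B$ fall into a finite list of isomorphism types depending only on $k$. So Lemma~\ref{lem:embed} embeds all these structures disjointly. The ends of their paths lie in the enlarged anchors, and hence form an $O(\rho)$-bounded family.

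For each colour $a$, request two disjoint $(k-1)$-tuples $\tpl u_a,\tpl v_a$ of new vertices with their tokens of colour $a$. The anchors $\{a\}$ form an $\eps$-bounded family, so Lemma~\ref{lem:embed} gives (i).

Finally, for each $a$ list $\tpl u_a$, then all paths of colour $a$ in the off states of the structures, and then $\tpl v_a$. They cover disjoint sets of tokens, so they are vertex-disjoint. Join consecutive members of all lists by one more application of Lemma~\ref{lem:embed}. Let $A$ consist of $Y$ and the items covered by the resulting $m$ paths. This set is $O(\rho)$-bounded and disjoint from $X$.

Given an admissible $L\subseteq X$, take the partition from Claim~\ref{cl:route} and turn on exactly the structures for the non-empty sets $B_N$. No end of any path changes, and now each item of $A\cup L$ is covered exactly once. In particular no vertex is repeated within a colour. This gives the paths $P_a(L)$ of (ii). \qed

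\section{Proof of the Covering Lemma}\label{sec:cover}

\subsection{Idea}
We first share each edge of $W$ fractionally among the colours so that every token receives almost exactly degree $k$. This is a form of regularity boosting~\cite{GKLO}. A stationary random walk, as in~\cite{JK}, turns the shares into weights on paths. Theorem~\ref{thm:EGJ} then rounds the weights, as in~\cite{JKS}.

\subsection{Proof}
All norms are maximum norms. Call a pair $(a,e)$ \emph{available} if $W$ contains $e$ and all tokens $(a,v)$ with $v\in e$. Each edge $e\in W$ is available with $m_e=(1-O(\gamma))m$ colours. For each token $(a,v)\in W$, all but $O(\gamma m)$ edges of $G$ at $v$ are available with $a$. Let $d(v)$ be the number of edges of $W$ at $v$ divided by the number of tokens of $W$ at $v$. The bound on $\partial W$ gives $d(v)=k+O(\eps)$.

\begin{claim}\label{cl:share}
There are weights $x(a,e)=(1\pm\frac12)/m$ on the available pairs such that $\sum_ax(a,e)=1$ for every edge $e\in W$, and $\sum_{e\ni v}x(a,e)=d(v)$ for every token $(a,v)\in W$.
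\end{claim}
\begin{proof}
For distinct $u,v$ there are $\Theta(m)$ sets $S$ with $S+u,S+v\in E(G)$: choose $k-2$ vertices freely, and the last as a common neighbour. Let $g_{uv}\in\mathbb R^{E(G)}$ be the average of $\mathbf 1_{S+u}-\mathbf 1_{S+v}$ over these sets, so that $\partial g_{uv}=u-v$. For $h\in\mathbb R^V$ with mean $\bar h$, put
\[
Rh:=\frac{\bar h}{km}\mathbf 1_{E(G)}+\frac1n\sum_{u\ne v}h(u)g_{uv}.
\]
Since $G$ is regular, $\partial Rh=h$. Each edge is in the support of at most $2kn$ of the $g_{uv}$, so $\|Rh\|=O(\|h\|/m)$.

Let $\cZ$ be the space of real functions $z$ on the tokens of $W$ with $\sum_az(a,v)=0$ for all $v$. Extend $z\in\cZ$ by zero to all tokens, and put $y(a,\cdot):=Rz(a,\cdot)$. By linearity $\sum_{a\in[m]}y(a,e)=0$. So for $e\in W$, the mean of $y(a,e)$ over the colours available with $e$ is $O(\gamma\|z\|/m)$. Subtract this mean from $y(a,e)$ to define $Tz$ on the available pairs. Then $\sum_aTz(a,e)=0$ and $\|Tz\|=O(\|z\|/m)$.

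For a function $x$ on the available pairs and a token $(a,v)\in W$, let $Dx(a,v):=\sum_{e\ni v}x(a,e)$. The map $DT$ sends $\cZ$ to itself. In passing from $y$ to $Tz$ we dropped $O(\gamma m)$ terms from each such sum and changed the others by $O(\gamma\|z\|/m)$. Therefore $\|DTz-z\|=O(\gamma\|z\|)$. For small $\gamma$ it follows that $DT$ is invertible on $\cZ$, with inverse of norm at most $2$.

Let $x_0(a,e):=1/m_e$ and $z_0(a,v):=d(v)-Dx_0(a,v)$. The definition of $d(v)$ gives $z_0\in\cZ$, and $\|z_0\|=O(\gamma)$. Then $x:=x_0+T(DT)^{-1}z_0$ is as required.
\end{proof}

\subsubsection*{Weighting paths}
Put $x(a,e):=0$ on all other pairs. Let $t:=\lceil1/\eps\rceil$, which we may assume is at least $2k$. We write $O_t$ when a constant may also depend on $t$.

Fix a colour $a$, and let $s_a:=\sum_ex(a,e)=\Theta(n)$. Generate a random sequence of $t$ vertices as follows. Start with an ordered edge, choosing each ordering of $e$ with probability $x(a,e)/(k!\,s_a)$. If $S$ is the set of the last $k-1$ vertices, append $v$ with probability proportional to $x(a,S+v)$. At least $(\eta-2\gamma)n$ vertices have positive weight at each step, so each sequence has probability $O_t(n^{-t})$.

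The initial distribution is symmetric in the $k$ coordinates, and each step samples from its conditional distribution given $k-1$ coordinates. Hence every window of $k$ consecutive entries has the initial distribution. In particular each entry equals $v$ with probability $d(v)/(ks_a)$, for $(a,v)\in W$.

For a sequence $P$ with no repeated vertex, let $w(a,P)$ be its probability multiplied by $s_a/(t-k+1)$. Thus $w(a,P)=O_t(n^{1-t})$. If we included sequences with repetitions and counted with multiplicity, an edge $e\in W$ would get total weight $\sum_ax(a,e)=1$. A token $(a,v)\in W$ would get
\[
\frac{t}{t-k+1}\cdot\frac{d(v)}k=1+O(\eps).
\]
Only $O_t(n^{t-2})$ coloured sequences contain a given item and repeat a vertex. Likewise only $O_t(n^{t-2})$ contain two given items. So under $w$ each item of $W$ has weight $1+O(\eps)$, and each pair of items has weight $O_t(1/n)$.

By stationarity, the paths with a given first or last edge have total weight at most $2/(t-k+1)$. So those which begin or finish with a given $(k-1)$-set have total weight $O(\eps n)$.

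\subsubsection*{Rounding}
Form a uniform hypergraph $\cH$ with $\lfloor n^tw(a,P)\rfloor$ edges for each coloured path $(a,P)$. Each such edge consists of the items the path covers and one private dummy vertex. An item lies in $O_t(n^{t-1})$ coloured paths, so all items of $W$ have degree $(1+O(\eps))n^t$. Let $\Delta$ be the maximum degree. Pairs have degree $O_t(n^{t-1})\le\Delta^{1-\delta}$, where $\delta:=1/(2t)$.

Consider the following subsets $Q$ of $W$: the set $Q_S$ of edges containing a given $(k-1)$-set $S$, the tokens of a given colour, and the tokens at a given vertex. Each has size at least $\eta n/2$. For each $Q$ take the weight function $h\mapsto|h\cap Q|$ on $E(\cH)$. For each $S$ also take the function which adds $1$ to $|h\cap Q_S|$ if the path of $h$ begins or finishes with $S$. These polynomially many functions have maximum $O_t(1)$ and total at least $\eta n\Delta/4$, whereas $\Delta^\delta=O(\sqrt n)$. So Theorem~\ref{thm:EGJ} applies.

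The resulting matching gives disjoint coloured paths which cover all but an $O(\eps)$ fraction of each $Q$. Hence the uncovered items are $O(\eps)$-bounded. Subtracting the two estimates for $S$ shows that $O(\eps n)$ paths begin or finish with $S$. Each colour has at most $n/t\le\eps n$ paths. So the ends are $O(\eps)$-bounded as well. \qed

\section{Conclusion}

We have determined which large regular intersecting $k$-graphs have a Hamilton decomposition. For $k\ge4$ divisibility of the degree is enough. For $k=3$ one has to check~\eqref{eq:criterion} on a basis of the cocycles, which takes polynomial time by Gaussian elimination. When this check fails, it would be interesting to know whether an $r$-regular host with $3\mid r$ still contains $r/3-1$ edge-disjoint tight Hamilton cycles.

Joos, K\"uhn and Sch\"ulke~\cite{JKS} also determine asymptotically the largest number of edge-disjoint tight Hamilton cycles in a $k$-graph with $\delta(G)\ge(1/2+o(1))n$ which is not regular. Theorem~\ref{thm:main} does not give the exact number, because a densest regular spanning subgraph need not be intersecting.

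Finally, the reservoir structures of~\cite{AKPP} exist in random $k$-graphs with edge probability $C(\log n)^3/n$. Ours rely on duplicating vertices and are much denser. We do not know whether exact packings of tight Hamilton cycles can be obtained in that range.

\end{document}
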